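# Companion forms over totally real fields for all primes, including weight one

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F\ne\mathbf Q$ be a totally real field and let $p$ be any prime. We allow $p=2$, and we allow $p$ to ramify in $F$. Write $\varepsilon$ for the $p$-adic cyclotomic character, $\bar\varepsilon$ for its reduction, and $[\bar\varepsilon]$ for the Teichmüller lift. Frobenius elements are arithmetic, and $v$ always denotes a place above $p$.

All weights are parallel. A *mod $p$ form* is a Hilbert cusp form over $\overline{\mathbf F}_p$ in the sense of Katz, of level prime to $p$. We write $\mathfrak n(\bar\rho)$ for the prime-to-$p$ Artin conductor of $\bar\rho$.

**Theorem A.** *Let $f$ be a mod $p$ eigenform of weight $2\le k\le p$ and level $\mathfrak n$, ordinary at every $v\mid p$. Suppose that $\bar\rho_f$ is irreducible and is tamely ramified at every $v\mid p$. Then there is a mod $p$ eigenform $f'$ of weight $k'=p+1-k$ and level $\mathfrak n$ with $\bar\rho_{f'}\cong\bar\rho_f\otimes\bar\varepsilon^{\,k'-1}$.*

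Call $\bar\rho:G_F\to\mathrm{GL}_2(\overline{\mathbf F}_p)$ *ordinarily modular* if it arises from a newform of weight two whose Galois representation is potentially ordinary and potentially crystalline at every $v\mid p$. This property is stable under twisting. By Hida theory [Hi], it holds as soon as $\bar\rho$ has a nearly ordinary modular lift. Theorem A follows from the next result.

**Theorem B.** *Let $\bar\rho$ be irreducible and ordinarily modular, and let $1\le k\le p-1$. Suppose that $\bar\rho|_{I_v}\cong\bar\varepsilon^{\,k-1}\oplus1$ for every $v\mid p$. Then $\bar\rho$ arises from a mod $p$ eigenform $f$ of weight $k$ and level $\mathfrak n(\bar\rho)$, with the following properties.*

1. *If $k=1$, its Fourier coefficients are given by the formal Euler product over all finite places*
$$\sum_{\mathfrak a}c(\mathfrak a,f)[\mathfrak a]=\prod_{w}\det\bigl(1-\mathrm{Frob}_w[w]\mid\bar\rho_{I_w}\bigr)^{-1}.\tag{1}$$
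2. *If $k\ge2$, then $f$ is ordinary. If $k\ge3$, or if $k=2$ and $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible, then $f$ lifts to a characteristic zero eigenform of the same weight and level.*

**Corollary C.** *Let $\bar\rho$ be irreducible and modular. If $p=2$, or if $p=5$ and the projective image is $\mathrm{PSL}_2(\mathbf F_5)$ or $\mathrm{PGL}_2(\mathbf F_5)$, assume that $\bar\rho$ is ordinarily modular. Then $\bar\rho$ arises from a mod $p$ eigenform of weight one if and only if it is unramified above $p$. The level can then be taken to be $\mathfrak n(\bar\rho)$.*

### Previous results

Over $\mathbf Q$, companion forms are due to Gross [Gr] and Coleman–Voloch [CV]. Gee [G1] proved Theorem A for $p$ odd and totally split and $2<k<p$. He then allowed general odd $p$ by using modularity lifting theorems [G2].

In weights at least two, this method led to the proof of the weight part of Serre's conjecture by Gee–Liu–Savitt [GLS], building on work of Barnet-Lamb–Gee–Geraghty, Gee–Kisin and Newton. That theorem assumes that $p>2$ and that $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible, and it excludes certain images when $p=5$.

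Companions of weight one need not lift to characteristic zero. They were constructed by Gee–Kassaei [GK] for $p$ unramified. The best result I know is that of Kassaei [Ka], who allows $p$ to ramify. He shows that a modular $\bar\rho$, unramified above $p$, arises in weight one provided that:

- $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues for every $v\mid p$;
- $p>2$ and $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible;
- for $p=3,5$, the projective image of $\bar\rho(G_{F(\zeta_p)})$ is not $\mathrm{PSL}_2(\mathbf F_p)$.

The level he obtains is bounded in terms of the conductor. The first hypothesis is essential to both papers, because without it the form they construct is zero. The converse, that weight one eigenforms are unramified above $p$, is due to Dimitrov–Wiese [DW] and Emerton–Reduzzi–Xiao [ERX]. For non-parallel weights, which we do not treat, see [DS].

### What is new

The main new result is the case $k=1$ of Theorem B. For ordinarily modular representations it removes all three hypotheses above, and it gives the optimal level. In particular, Frobenius may be scalar and $p$ may be $2$. In higher weight, Theorem B covers the small images excluded from [GLS], including $\mathrm{PGL}_2(\mathbf F_5)$. Thus Theorem A holds for every $p$ and every $2\le k\le p$, with no condition on the image beyond irreducibility.

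### Method

In §2 we prove a classicality criterion: a weight one form on the ordinary locus which satisfies the Hecke recursion at each $v\mid p$ has no poles. In §§3–5 we produce such a form from congruences between forms of weight two. These congruences come from an explicit determinantal model of an ordinary deformation ring with a marked Frobenius eigenvalue. Induced representations are treated in §6.

The use of "doubling" to detect weight one comes from Wiese [W2] and Calegari–Geraghty [CG]; see also [Ca]. Snowden [Sn] proved the Cohen–Macaulay property for closely related rings and noted that it makes global deformation rings torsion-free. The global strategy is that of Khare–Wintenberger [KW], first applied to companion forms in [G2].

## 2. Forms on the ordinary locus

### 2.1. Geometric facts

Fix a level $\mathfrak n$ prime to $p$. Let $X/\overline{\mathbf F}_p$ be the special fibre of the Pappas–Rapoport moduli space with $\mu_N$-level structure, where $N\in\mathfrak n$ is a sufficiently divisible integer prime to $p$. It is smooth. Let $\omega$ be the determinant of the Hodge bundle and let $X^\circ$ be the ordinary locus.

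Each component of $X$ contains a standard cusp, given by the Tate object $(\mathbf G_m\otimes\mathfrak d^{-1})/q^{M}$ for a fractional ideal $M$. Let $\mathcal M_k$ be the space of sections $f$ of $\omega^k$ over $X^\circ$ whose expansions at these cusps have the form
$$\sum_{\xi\in M,\ \xi\gg0}c(\xi M^{-1},f)\,q^\xi .$$
We set $c(\mathfrak a,f)=0$ if $\mathfrak a$ is not integral. The coefficients determine $f$.

We use the same normalisation in characteristic zero. A normalised eigenform $g$ of weight $\kappa$ and character $\psi$ then has $\det\rho_g=\psi\varepsilon^{\kappa-1}$, and $c(\mathfrak l,g)=\operatorname{tr}\rho_g(\mathrm{Frob}_{\mathfrak l})$ at good primes. For a prime $w$, define operators on expansions by
$$c(\mathfrak a,U_wf)=c(\mathfrak aw,f),\qquad c(\mathfrak a,V_wf)=c(\mathfrak aw^{-1},f).$$

We use the following facts from [RX] and [Di]. Let $\Sigma_v$ be the set of embeddings $F_v\to\overline{\mathbf Q}_p$. It carries a transitive cyclic permutation $\theta\mapsto\theta'$, written $\sigma^{-1}$ in [Di]. There are also integers $n_\theta\in\{1,p\}$, and $n_\theta=p$ for at least one $\theta$ in each $\Sigma_v$.

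**(G1)** The partial Hasse invariants $H_\theta$ have nonzero constant $q$-expansions. They cut out smooth divisors $Z_\theta$, with no common components, whose union is $X\smallsetminus X^\circ$. The total Hasse invariant $H$ has weight $p-1$ and expansion $1$, and it vanishes on every $Z_\theta$.

**(G2)** The Kodaira–Spencer isomorphism identifies the canonical bundle $K_X$ with $\omega^2$. At a standard cusp, it takes the invariant top form of the torus $\operatorname{Spec}\overline{\mathbf F}_p[M]$ to a nonzero constant times the standard generator.

**(G3)** There is a finite flat partial Frobenius $\Phi_v:X\to X$ of degree $\mathbf Nv$. It satisfies
$$\Phi_v^*Z_\theta=\begin{cases}n_\theta Z_{\theta'}&\theta\in\Sigma_v,\\ Z_\theta&\theta\notin\Sigma_v,\end{cases}\qquad\qquad \Phi_v^*\omega\cong\omega\Bigl(\sum_{\theta\in\Sigma_v}Z_\theta\Bigr),$$
where the inclusion $\omega\to\Phi_v^*\omega$ is multiplication by $\prod_{\theta\in\Sigma_v}H_\theta$. It takes the Tate object for $M$ to the one for $vM$, and it respects the standard generators of $\omega$ up to nonzero constants.

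In (G3) we have composed the map of [Di, §6] with the automorphism $A\mapsto A\otimes_{\mathcal O_F}v$, so that standard cusps go to standard cusps. The formula for $\Phi_v^*Z_\theta$ holds because $\Phi_v^*H_\theta$ and $H_{\theta'}^{n_\theta}$ have the same weight and nonzero constant expansions.

### 2.2. Poles

For $f\in\mathcal M_k$, let $m_\theta(f)\in\mathbf Z\cup\{-\infty\}$ be the largest order of pole of $f$ along a component of $Z_\theta$. Since $X$ is smooth, $f$ is holomorphic if and only if $m_\theta(f)\le0$ for all $\theta$.

**Lemma 2.1.** *The operators $U_v$ and $V_v$ preserve $\mathcal M_k$. For $\theta\in\Sigma_v$ we have*
$$m_{\theta'}(V_vf)=n_\theta\, m_\theta(f)+k,\qquad m_\theta(U_vf)\le\left\lceil\frac{m_{\theta'}(f)+2-k}{n_\theta}\right\rceil .$$
*For $\theta\notin\Sigma_v$ we have $m_\theta(V_vf)=m_\theta(f)$.*

*Proof.* Assume $f\ne0$. We may ignore a nonzero constant on each component of $X$. By (G1) and (G3),
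$$V_vf=\Phi_v^*f\cdot\prod_{\theta\in\Sigma_v}H_\theta^{-k}.$$
Since $\Phi_v$ is finite and surjective, this gives both assertions about $V_v$.

For any line bundle $\mathcal L$, the trace of $\Phi_v$ gives a map
$$\Phi_{v*}(K_X\otimes\Phi_v^*\mathcal L)\longrightarrow K_X\otimes\mathcal L.\tag{2}$$
Let $b$ be the claimed upper bound. Take $\mathcal L=\omega^{k-2}(bZ_\theta+D)$, where $D$ is a large multiple of the sum of the other Hasse divisors. By (G2) and (G3), sections of $K_X\otimes\Phi_v^*\mathcal L$ are sections of $\omega^k$ that are allowed a pole of order $n_\theta b+k-2$ along $Z_{\theta'}$ and large poles along the other divisors. So $f$ is such a section. Its image under (2) is regular on $X^\circ$ and has a pole of order at most $b$ along $Z_\theta$.

It remains to identify this image. At a standard cusp, $\Phi_v$ is the completion of the map of tori
$$\operatorname{Spec}\overline{\mathbf F}_p[M]\to\operatorname{Spec}\overline{\mathbf F}_p[vM],$$
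which has the same degree $\mathbf Nv$. In suitable coordinates, this map raises some coordinates to the $p$-th power and fixes the rest. Its trace is therefore a product of one-variable Cartier operators. In terms of invariant top forms, it retains $q^\xi$ when $\xi\in vM$ and kills it otherwise. By (G2), the image of $f$ is $U_vf$. ∎

**Proposition 2.2.** *Let $f\in\mathcal M_1$. Suppose that for every $v\mid p$ there are scalars $a_v$ and $d_v\neq0$ with*
$$U_vf+d_vV_vf=a_vf.$$
*Then $f$ is holomorphic.*

*Proof.* Write $m_\theta=m_\theta(f)$. Fix $v$ and $\theta\in\Sigma_v$, and compare poles along $Z_{\theta'}$ in the identity $d_vV_vf=a_vf-U_vf$. Lemma 2.1 gives
$$n_\theta m_\theta+1\le\max\left(m_{\theta'},\ \left\lceil\frac{m_{\theta''}+1}{n_{\theta'}}\right\rceil\right).\tag{3}$$
Suppose that $m=\max_{\theta\in\Sigma_v}m_\theta\ge1$, and choose $\theta$ with $m_\theta=m$.

The left side of (3) is at least $m+1$, with equality only if $n_\theta=1$. The right side is at most $m+1$. Since $\lceil(m+1)/p\rceil\le m$, equality on the right requires $n_{\theta'}=1$ and $m_{\theta''}=m$.

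Hence $n_\theta=n_{\theta'}=1$, and the argument can be repeated with $\theta''$ in place of $\theta$. Going round the cycle shows that $n_\theta=1$ on all of $\Sigma_v$, a contradiction. ∎

### 2.3. Reduction of forms with level at $p$

Put $\mathfrak p=\prod_{v\mid p}v$. The following lemma is standard.

**Lemma 2.3.** *Let $g$ be a cusp form of weight $\kappa$, level $\mathfrak{np}$ and character $\psi$, with coefficients in $\overline{\mathbf Z}_p$. Suppose that $\psi[\bar\varepsilon]^{\kappa-k}$ is unramified above $p$. Then its expansion reduces to that of some $h\in\mathcal M_k$. If $h$ is holomorphic, it is a mod $p$ cusp form of level $\mathfrak n$ and character $\bar\psi\bar\varepsilon^{\,\kappa-k}$.*

*Proof.* By the $q$-expansion principle [DR, §§4–5], $g$ is integral on the moduli scheme with $\mu_{Np}$-level structure. The special fibre of that scheme is the Igusa cover of $X^\circ$, which is étale with group $(\mathcal O_F/p)^\times$.

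On this cover, $\omega$ has a canonical generator $a$ with expansion $1$ and diamond character $\bar\varepsilon^{-1}$. Thus $h=\bar g\,a^{k-\kappa}$ descends to $X^\circ$. It inherits from $g$ its invariance under $U_1(\mathfrak n)$ and its vanishing at the cusps. ∎

## 3. Local deformation rings

In §§3–6, $\bar\rho$ and $k$ are as in Theorem B, and $\mathfrak n=\mathfrak n(\bar\rho)$. Let $E/\mathbf Q_p$ be a sufficiently large finite extension, with ring of integers $\mathcal O$, uniformiser $\varpi$ and residue field $\mathbf F$.

Let $\psi$ be the Teichmüller lift of $\bar\varepsilon^{-1}\det\bar\rho$, and put $\mu=\psi\varepsilon$. Then $\psi$ is totally even, and $\psi|_{I_v}=[\bar\varepsilon]^{k-2}$. Let $S$ be the set of places dividing $\mathfrak np\infty$. For $w\in S$, let $R_w$ be the universal lifting ring of $\bar\rho|_{G_{F_w}}$ with determinant $\mu$.

### 3.1. Places above $p$

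Define $P_v\in\mathbf F[u]$ as follows.

- If $k=1$, then $P_v=u^2-a_vu+d_v$ is the characteristic polynomial of $\bar\rho(\mathrm{Frob}_v)$.
- If $k\ge2$, then $P_v=u-\alpha_v$, where $\alpha_v$ is an eigenvalue of Frobenius on $\bar\rho_{I_v}$.

Put $C_v=\mathbf F[u]/(P_v)$. When $k=1$ and the eigenvalues coincide, $C_v$ is not reduced. Part (b) below keeps track of this nilpotent structure.

**Proposition 3.1.** *There is a finite $R_v$-algebra $B_v$, generated by one element $u_v$, with the following properties.*

*(a) It is $\mathcal O$-flat. Each local factor has residue field $\mathbf F$ and is Cohen–Macaulay of dimension $4+[F_v:\mathbf Q_p]$.*

*(b) There is a map $B_v\to C_v$ which sends $u_v$ to $u$ and kills the maximal ideal of $R_v$.*

*(c) For any map from $B_v$ to a finite local $E$-algebra, the corresponding lift is conjugate to*
$$\begin{pmatrix}\mu\lambda^{-1}&*\\0&\lambda\end{pmatrix},$$
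*where $\lambda$ is unramified and $\lambda(\mathrm{Frob}_v)=u_v$. If the target is a field, the lift is potentially Barsotti–Tate of inertial type $\psi\oplus1$.*

*Proof.* Write $G=G_{F_v}$ and $d=[F_v:\mathbf Q_p]$. Let $\Lambda$ be the completion of $\mathcal O[u]$ at $(\varpi,P_v)$. It is a product of one or two power series rings over $\mathcal O$. Let $\lambda:G\to\Lambda^\times$ be the unramified character sending Frobenius to $u$. Put $\eta=\psi\lambda^{-2}$ and $\chi=\varepsilon\eta$.

*Step 1: a free module of cocycles.* This step follows [K1, §2.4] and [KW, §3.2]. Let $N$ be a $\Lambda$-module of finite length. We define a submodule $Z(N)\subset Z^1(G,N(\chi))$. If $\psi$ is ramified at $v$, take all cocycles. Otherwise take the kernel of
$$Z^1(G,N(\chi))\to H^1(I_v,N(\chi))=(F_v^{\rm nr})^\times\otimes N(\eta)\xrightarrow{\ \rm val\ }N(\eta).\tag{4}$$
Local duality and the Euler characteristic formula give
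$$\operatorname{length}Z^1(G,N(\chi))=(d+1)\operatorname{length}N+\operatorname{length}N(\eta)_G.$$

If $\psi$ is ramified, the last term is zero. If $\psi$ is unramified, the image of (4) is $N(\eta)^G$. Indeed, restriction surjects onto the Frobenius invariants of $H^1(I_v,N(\chi))$, and a uniformiser of $F_v$ splits the valuation map equivariantly. Moreover, $N(\eta)^G$ and $N(\eta)_G$ have equal length.

In both cases $\operatorname{length}Z(N)=(d+1)\operatorname{length}N$. The functor $Z$ is left exact, so it is exact. Passing to the limit gives a free $\Lambda$-module of continuous cocycles $G\to\Lambda(\chi)$ whose tensor product with any $N$ is $Z(N)$. Let $z_0,\dots,z_d$ be a basis. The coboundary $\chi-1$ lies in this module, so
$$\chi-1=\sum_it_iz_i\qquad\text{with }t_i\in\Lambda.$$

*Step 2: the ring.* Let $A_0,\dots,A_d$ be $2\times2$ matrices of indeterminates. Let $D_0$ be the polynomial ring over $\Lambda$ in their entries, modulo the $2\times2$ minors of the $2\times(2d+2)$ matrix $(A_0|\cdots|A_d)$. Put
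$$D=D_0/(\operatorname{tr}A_i-t_i:\ 0\le i\le d).$$
The entries of $\operatorname{adj}(A_i)A_j$ are minors, so $A_iA_j=t_iA_j$ in $D$.

Set $A(g)=\sum_iz_i(g)A_i$. Then
$$\det A(g)=0,\qquad\operatorname{tr}A(g)=\chi(g)-1,\qquad A(g)A(h)=(\chi(g)-1)A(h).$$
The cocycle relation reads $A(gh)=A(g)+\chi(g)A(h)$. It follows that
$$\rho(g)=\lambda(g)\bigl(1+A(g)\bigr)$$
is a homomorphism with determinant $\lambda^2\chi=\mu$.

*Step 3: the point with values in $C_v$.* We construct a $\Lambda$-algebra map $D\to C_v$ taking $\rho$ to $\bar\rho$.

If $\bar\rho|_G$ is ramified, then $C_v=\mathbf F$ and $\bar\rho=\bar\lambda\bar\chi\oplus\bar\lambda$. Send $A_i$ to $t_i$ times the projector onto the first summand.

If $\bar\rho|_G$ is unramified, put $T=u^{-1}\bar\rho(\mathrm{Frob}_v)-1\in M_2(C_v)$. Over $C_v$, the character $\chi$ is unramified and $u$ is a root of the characteristic polynomial of Frobenius. Therefore
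$$\det T=0,\qquad\operatorname{tr}T=\chi(\mathrm{Frob}_v)-1.$$
Let $z$ be the unramified $C_v(\chi)$-valued cocycle with $z(\mathrm{Frob}_v)=1$. It lies in $Z(C_v)$, so $z=\sum b_iz_i$ with $b_i\in C_v$.

Send $A_i$ to $b_iT$. The minors vanish because $\det T=0$. The identity $\chi-1=(\operatorname{tr}T)z$ gives $t_i=b_i\operatorname{tr}T$, so the trace relations hold. The resulting representation $\lambda(1+zT)$ is unramified and agrees with $\bar\rho$ on Frobenius.

Let $B_v$ be the completion of $D$ along the kernel of $D\to C_v$, and let $u_v$ be the image of $u$. The lift $\rho$ makes $B_v$ an $R_v$-algebra, and (b) holds.

*Step 4: finiteness.* Modulo each maximal ideal of $\Lambda$, the $z_i$ are linearly independent functions on $G$. By Nakayama's lemma, the vectors $(z_i(g))_i$ generate $\Lambda^{d+1}$. Hence each $A_i$ is a $\Lambda$-linear combination of the matrices $\lambda(g)^{-1}\rho(g)-1$.

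If $\phi$ lifts Frobenius, then $\det(\rho(\phi)-u_v)=0$, so $u_v$ is integral over $R_v$. The subring $R_v[u_v]$ is therefore compact and dense, so it equals $B_v$.

*Step 5: proof of (a).* By Hochster–Eagon [HE], $D_0$ is Cohen–Macaulay. It has dimension $2d+5$ at the maximal ideals in question.

A geometric point of a closed fibre of $D$ over $\Lambda$ is a tuple of matrices with prescribed traces whose images lie in a common line. For a fixed line, these tuples form an affine space of dimension $d+1$. So the fibre has dimension at most $d+2$.

The fibre is cut out of $D_0$ by $d+3$ elements: the trace equations, $\varpi$, and a second parameter of $\Lambda$. These elements therefore form a regular sequence, which proves (a).

*Step 6: proof of (c).* In characteristic zero $\chi\ne1$, so some $t_i$ is a unit. Then $e=A_i/t_i$ is an idempotent of rank one with $eA_j=A_j$ for all $j$. In a basis adapted to $e$,
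$$\rho=\lambda\begin{pmatrix}\chi&\sum b_jz_j\\0&1\end{pmatrix}$$
for some scalars $b_j$.

Suppose the target is a field. If $\eta\ne1$, then $H^1(G,\varepsilon\eta)=H^1_f(G,\varepsilon\eta)$. If $\eta=1$, the extension class has valuation zero by (4), so it again lies in $H^1_f$. Thus $\rho$ is potentially crystalline with Hodge–Tate weights $0,1$ and has the stated type. ∎

### 3.2. The other places

For $w\mid\infty$, let $B_w$ be the quotient of $R_w$ on which complex conjugation has trace zero. It is a completion of $\mathcal O[a,b,c]/(a^2+bc-1)$. So it is $\mathcal O$-flat and Cohen–Macaulay of dimension $3$.

At finite places we use the usual minimal lifts; compare [KW, §3.3].

**Lemma 3.2.** *For $\mathfrak l\mid\mathfrak n$ there are a quotient $B_{\mathfrak l}\cong\mathcal O[[x,y,z]]$ of $R_{\mathfrak l}$ and an element $a_{\mathfrak l}\in B_{\mathfrak l}$ with the following properties. All characteristic zero points have the same inertial type, and their conductor is that of $\bar\rho$. At these points and at the closed point, $a_{\mathfrak l}$ specialises to the trace of Frobenius on the inertia coinvariants.*

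*Proof.* There are four cases. In the first three, residual characters are lifted by Teichmüller lifts.

(i) Suppose $\bar\rho=\bar\nu\otimes\bar r$ with $\bar r$ unramified. Take all $\nu\otimes r$ with $r$ unramified of determinant $\mu\nu^{-2}$.

(ii) Suppose $\bar\rho=\bar\nu\otimes\bar r$ with $\bar r(I_{\mathfrak l})$ nontrivial and unipotent. Take $\nu\otimes r$, where $r$ sends a generator of tame inertia and a Frobenius lift to
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}a\,\mathbf N\mathfrak l&b+x\\0&a\end{pmatrix}.$$
Here $a,b\in\mathcal O$ are chosen to give the correct reduction and determinant. Then conjugate by $\left(\begin{smallmatrix}1+y&0\\z&1\end{smallmatrix}\right)$.

(iii) Suppose $\bar\rho=\bar\nu_1\oplus\bar\nu_2$ with ramified ratio. Take $\nu_1\gamma\oplus\mu(\nu_1\gamma)^{-1}$, where $\gamma$ is unramified and sends Frobenius to $1+x$. Then conjugate by $\left(\begin{smallmatrix}1&y\\z&1\end{smallmatrix}\right)$.

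(iv) Suppose $\bar\rho|_{G_{F_{\mathfrak l}}}$ is irreducible. Take the conjugates, under the formal group of $\mathrm{PGL}_2$, of one lift with determinant $\mu$. For odd $p$, such a lift exists by the Fong–Swan theorem and twisting. For $p=2$, the representation is induced from a quadratic extension $L$. Lift the inducing character, and correct the determinant by a residually trivial character of $L^\times$ with prescribed restriction to $F_{\mathfrak l}^\times$. This is possible because the group of principal units of $\overline{\mathbf Z}_p$ is divisible.

In each case the three parameters give independent tangent vectors, so $R_{\mathfrak l}\to\mathcal O[[x,y,z]]$ is surjective. Reduction preserves the Swan conductor, and by construction it preserves the dimensions of the inertia invariants and coinvariants. The coinvariants are either zero or given by one of the displayed characters, and this defines $a_{\mathfrak l}$. ∎

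## 4. The global ring

In this section we assume:

**(H)** Either $p$ is odd and $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible, or $p=2$ and $\bar\rho$ has non-solvable image.

By Clifford theory and Dickson's classification, (H) holds unless $\bar\rho$ is induced from a quadratic extension.

Let $R_S$ be the universal deformation ring with determinant $\mu$, unramified outside $S$. It is topologically generated by traces. Let $R_S^\square\cong R_S[[y_1,\dots,y_{4|S|-1}]]$ be the version framed at all places of $S$. Put
$$R^{\rm loc}=\widehat{\bigotimes}_{w\in S}R_w,\qquad B=\widehat{\bigotimes}_{w\in S}B_w,\qquad R=(R_S^\square\otimes_{R^{\rm loc}}B)/(y_1,\dots,y_{4|S|-1}).$$
The ring $R$ is finite over $R_S$ and is generated over it by the $u_v$. Write $\rho_R$ for the deformation over $R$. Proposition 3.1(b) gives a map
$$R\longrightarrow C=\bigotimes_{v\mid p}C_v\tag{5}$$
which kills the maximal ideals of $R_S$ and $R^{\rm loc}$, and sends $u_v$ to $u\in C_v$. In particular, $R\ne0$.

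We use the following modularity lifting theorem. *If $\bar\rho$ is ordinarily modular and satisfies (H), then every finitely ramified lift with determinant $\mu$ which is potentially ordinary and potentially Barsotti–Tate at all $v\mid p$ arises from a newform of weight two.* For odd $p$ this is [K1, Theorem 3.5.5], with the exceptional case at $p=5$ supplied by Khare–Thorne [KT]. For $p=2$ it is [K2, Theorem 3.3.5]. Thus every $\overline{\mathbf Q}_p$-point of $R$ is modular.

**Proposition 4.1.** *The ring $R$ is finite over $\mathcal O$.*

*Proof.* Let $\mathfrak q$ be a prime of $R$ containing $\varpi$, and let $\rho_{\mathfrak q}=\rho_R\bmod\mathfrak q$. It suffices to show that each $\rho_{\mathfrak q}$ has finite image. Its traces are then algebraic over $\mathbf F$, so $R/\mathfrak q$ is finite. Hence $R/\varpi$ is Artinian, and $R$ is finite over $\mathcal O$.

Each $B_w$ is $\mathcal O$-flat, so its characteristic zero points are Zariski dense. Therefore $\rho_{\mathfrak q}$ satisfies every closed local condition that these points satisfy.

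In each case below, we show that $\rho_{\mathfrak q}$, a restriction of it, or a restriction of its symmetric cube is classified by a deformation ring $R'$ that is finite over $\mathcal O$. The map $R'\to R/\mathfrak q$ then factors through the residue field of $R'$, so $\rho_{\mathfrak q}$ has finite image.

*Case 1: $p$ is odd, and if $p=5$ the projective image is not $\mathrm{PGL}_2(\mathbf F_5)$.* Gee [G3, Proposition 3.1.5] proves the following under our hypotheses. Choose an irreducible component of a fixed-type lifting ring at each finite place of $S$, taking an ordinary potentially Barsotti–Tate component above $p$. Then the resulting global deformation ring is finite over $\mathcal O$. By Proposition 3.1(c) and Lemma 3.2, $\rho_{\mathfrak q}$ is classified by one of these rings.

*Case 2: $p=5$ and the projective image is $\mathrm{PGL}_2(\mathbf F_5)$.* Let $\pi$ be a weight two automorphic representation witnessing ordinary modularity. Choose a solvable CM extension $L/F$, with maximal totally real subfield $L^+$, such that:

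- $L$ is linearly disjoint from the field cut out by $\bar\rho$ and $\bar\varepsilon$;
- the finite places of $L^+$ above $S$, and those above the ramified places of $\pi$, split in $L$;
- $\psi$ and $\pi$ become unramified above $5$, and $\pi$ becomes ordinary there.

By Kim–Shahidi [KS] and solvable base change, $\mathrm{Sym}^3\bar\rho|_{G_L}$ arises from an ordinary, regular algebraic, polarisable cuspidal representation of $\mathrm{GL}_4(\mathbf A_L)$.

The group $\bar\rho(G_{L(\zeta_5)})$ contains $\mathrm{SL}_2(\mathbf F_5)$ as a normal subgroup of index prime to $5$. The nontrivial irreducible representations of $\mathrm{SL}_2(\mathbf F_5)$ in characteristic $5$ are adequate except in dimensions $2$ and $3$ [GHT, Corollary 9.4]. Hence $\mathrm{Sym}^3\bar\rho(G_{L(\zeta_5)})$ is adequate. Also $\zeta_5\notin L$.

Under these hypotheses, [Th, Theorem 10.2] gives finiteness over $\mathcal O$ of the polarised deformation ring which is semistable ordinary of fixed regular weight above $5$ and unrestricted at a fixed finite set of other split places.

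The representation $\mathrm{Sym}^3\rho_{\mathfrak q}$ is symplectic with totally odd multiplier $\mu^3$, so its restriction to $G_L$ is polarised; see [BLGGT, §1.1]. By Proposition 3.1(c) and density, it satisfies the ordinary condition with Hodge–Tate weights $0,1,2,3$. So it is classified by Thorne's ring.

*Case 3: $p=2$.* Here we use Kisin's $2$-adic patching theorem [K2, §§3.2–3.3]. Finiteness follows from it in the standard way, as in [KW, Theorem 10.1]. We recall the deduction.

The base change in the proof of [K2, Theorem 3.3.5] depends only on the given modular lift, the determinant and the local types. It gives a solvable totally real extension $F'/F$ preserving the image of $\bar\rho$. Over $F'$, our local families become ordinary Barsotti–Tate above $2$, and unramified or Steinberg at the other finite places. Moreover, $\bar\rho|_{G_{F'}}$ arises from a form with the same determinant and the same local behaviour.

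Let $R'$ be the deformation ring over $F'$ for these conditions. Kisin constructs a patched ring $R_\infty$ over a power series $\mathcal O$-algebra $S_\infty$, with $R'$ a quotient of $R_\infty\otimes_{S_\infty}\mathcal O$. He also constructs an $R_\infty$-module which is finite over $S_\infty$, and shows that it has full support. Hence $R_\infty$ is finite over $S_\infty$, and $R'$ is finite over $\mathcal O$. This ring classifies $\rho_{\mathfrak q}|_{G_{F'}}$. ∎

**Proposition 4.2.** *The ring $R$ is free over $\mathcal O$. If $\bar\rho$ is not induced, then $R[1/p]$ is reduced.*

*Proof.* Under (H), for some $r\ge0$ there is a presentation
$$R_S^\square\cong R^{\rm loc}[[x_1,\dots,x_{r+|S|-1}]]/(f_1,\dots,f_r);$$
see [K3, Proposition 4.1.5] and [KW, §4]. By §3, each local factor of $B$ is Cohen–Macaulay of dimension
$$1+\sum_{v\mid p}\bigl(3+[F_v:\mathbf Q_p]\bigr)+3\,\#\{\mathfrak l\mid\mathfrak n\}+2[F:\mathbf Q]=1+3|S|.$$
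So each local factor of $R$ is the quotient of a Cohen–Macaulay ring of dimension $r+4|S|$ by $r+4|S|-1$ elements. By Proposition 4.1, these elements together with $\varpi$ form a system of parameters, and hence a regular sequence. Thus $R$ is torsion-free, and so it is free.

For reducedness, consider a map $R\to E'[\delta]/(\delta^2)$ lifting a point $x:R\to E'$, with $E'/E$ finite. It defines a class in $H^1(G_{F,S},\operatorname{ad}^0\rho_x)$.

By Proposition 3.1(c), the deformation is, at each $v\mid p$, an extension of an unramified representation by a de Rham representation all of whose Hodge–Tate weights equal that of $\varepsilon$. Such an extension is de Rham.

The representation $\rho_x$ is modular, so by local–global compatibility its Weil–Deligne representations are generic. It follows that $H^1_g=H^1_f$ above $p$, and $H^1=H^1_f$ at the other finite places. Our class therefore lies in $H^1_f(F,\operatorname{ad}^0\rho_x)$.

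Newton–Thorne [NT] prove that this group vanishes for every non-CM Hilbert newform of regular weight and every prime $p$. Our form is not CM, because $\bar\rho$ is not induced. So the deformation is trivial, and the tangent vector vanishes on $R_S$. It also vanishes on $u_v$, which is the scalar by which Frobenius acts on the inertia coinvariants.

Thus all tangent spaces of the finite $E$-algebra $R[1/p]$ are zero, and it is reduced. ∎

## 5. Construction of the forms

Continue to assume (H). Since $R$ is nonzero and free over $\mathcal O$, it has a point $x:R\to\overline{\mathbf Q}_p$.

For each such point, the associated newform has weight two and character $\psi$. By §3 and local–global compatibility (see [Sk] for the places above $p$), its level is $\mathfrak n$ times the product of those $v$ at which $\psi$ ramifies. It has an ordinary stabilisation $g_x$ of level $\mathfrak{np}$ with $U_v$-eigenvalue $x(u_v)$.

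### 5.1. Weights $k\ge2$

If $k=2$, then $\psi$ is unramified above $p$. The newform has level $\mathfrak n$, and its reduction is the required form.

If $k\ge3$, apply the following lemma to $g_x$.

**Lemma 5.1.** *Let $p$ be odd. Let $g$ be an ordinary $p$-stabilised newform of weight $\kappa\ge1$, tame level $\mathfrak n$ and character $\psi'$, lifting $\bar\rho$. Suppose that $k\ge3$ and that $\psi'[\bar\varepsilon]^{\kappa-k}$ is unramified above $p$. Then $\bar\rho$ arises from an ordinary characteristic zero eigenform of weight $k$ and level $\mathfrak n$.*

*Proof.* By [Wi, Theorem 3], $g$ lies in a Hida family. Its specialisation of weight $k$ and character $\psi'[\bar\varepsilon]^{\kappa-k}$ is classical [Hi].

At each $v\mid p$, this specialisation has unramified central character and a unit $U_v$-eigenvalue. So its local component is unramified or an unramified twist of Steinberg. In the second case the square of the eigenvalue is a unit times $(\mathbf Nv)^{k-2}$, which is impossible for $k\ge3$. ∎

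### 5.2. Weight one

Let $k=1$, and assume that $\bar\rho$ is not induced. Define $T(\mathfrak a)\in R$ by
$$\sum_{\mathfrak a}T(\mathfrak a)[\mathfrak a]=\prod_{\mathfrak l\nmid\mathfrak np}\det\bigl(1-\rho_R(\mathrm{Frob}_{\mathfrak l})[\mathfrak l]\bigr)^{-1}\prod_{\mathfrak l\mid\mathfrak n}\bigl(1-a_{\mathfrak l}[\mathfrak l]\bigr)^{-1}\prod_{v\mid p}\bigl(1-u_v[v]\bigr)^{-1}.$$
Then $x(T(\mathfrak a))=c(\mathfrak a,g_x)$ for every point $x$.

Let $\ell_v:C_v\to\mathbf F$ be the linear map with $\ell_v(1)=1$ and $\ell_v(u)=a_v$. The relation $u^2=a_vu-d_v$ gives
$$\sum_{m\ge0}\ell_v(u^m)Y^m=(1-a_vY+d_vY^2)^{-1}.\tag{6}$$
Compose $\bigotimes_v\ell_v$ with (5). Since $R$ is free, the composite lifts to an $\mathcal O$-linear map $\ell:R\to\mathcal O$. Since $R[1/p]$ is reduced, we can write $\ell=\sum_x b_x\,x$ with $b_x\in\overline{\mathbf Q}_p$.

The form $g=\sum_xb_xg_x$ has weight two, level $\mathfrak{np}$ and character $\psi$. The $b_x$ need not be integral, but the Fourier coefficients
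$$c(\mathfrak a,g)=\ell(T(\mathfrak a))$$
lie in $\mathcal O$. Since $\psi[\bar\varepsilon]$ is unramified above $p$, Lemma 2.3 gives $f\in\mathcal M_1$ with the reduced expansion.

By (6), the coefficients of $f$ satisfy (1). In particular $c(\mathcal O_F,f)=1$, and
$$U_vf+d_vV_vf=a_vf\qquad\text{for all }v\mid p.$$
By Proposition 2.2, $f$ is holomorphic. It is therefore a nonzero mod $p$ form of weight one, level $\mathfrak n$ and character $\det\bar\rho$. By (1), it is an eigenform with representation $\bar\rho$.

## 6. Induced representations

To finish the proof of Theorem B, suppose that $\bar\rho=\operatorname{Ind}_{G_K}^{G_F}\bar\chi$ for a quadratic extension $K/F$. Let $\chi$ be the Teichmüller lift of $\bar\chi$.

### 6.1. Odd $p$

The image of $\bar\rho$ has order prime to $p$. The lift $\rho=\operatorname{Ind}\chi$ has the same kernel and is totally odd. So it arises from a newform of weight one [JL], of tame level $\mathfrak n$. If $k=1$, the reduction of this newform satisfies (1), and we are done.

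Let $k\ge2$. At each $v\mid p$ we have $\rho|_{G_{F_v}}=\chi_1\oplus\chi_2$, with $\chi_2$ unramified and $\chi_1|_{I_v}=[\bar\varepsilon]^{k-1}$. Let $g$ be the stabilisation of level $\mathfrak{np}$ with $U_v$-eigenvalue $\chi_2(\mathrm{Frob}_v)$. If $k\ge3$, apply Lemma 5.1.

Suppose that $k=2$. Lemma 2.3 gives $h\in\mathcal M_2$ with the reduced expansion of $g$. We must show that $h$ is holomorphic.

Put $V=\prod_{v\mid p}V_v$. On adelic forms in characteristic zero, $V$ is a normalised right translation, so it is invertible and respects products. The form $g'=V^{-1}g$ is an eigenvector for the lower triangular Iwahori subgroup
$$J\subset\mathcal K=\prod_{v\mid p}\mathrm{GL}_2(\mathcal O_{F_v}),$$
and its eigenvalues are $(p-1)$-th roots of unity.

**Claim.** *For every $\gamma\in\mathcal K$, the translate $\gamma g'$ has $p$-integral Fourier coefficients.*

The Whittaker function factorises, so we may work at one place $v$. The cosets of the lower Iwahori subgroup are represented by upper unipotent matrices and the Weyl element $w$. The unipotent matrices multiply Fourier coefficients by roots of unity, so only $w$ needs attention.

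Put $q=\mathbf Nv$ and $\alpha=\chi_2(\mathrm{Frob}_v)$. Use an additive character of conductor $\mathcal O_{F_v}$, and write Kirillov functions as $|y|^{1/2}c(y)$, so that $c$ gives the Fourier coefficients. The function $c$ attached to $g'$ is invariant under units, and
$$\int c(y)|y|^s\,d^\times y=\frac{q^s}{1-\alpha q^{-s}}.$$
By the local functional equations [JL], $(\chi_1\chi_2)^{-1}wc$ is also invariant under units, and
$$\int(wc)(y)\,(\chi_1\chi_2)^{-1}(y)\,|y|^{1-s}\,d^\times y=L(1-s,\pi_v^\vee)\cdot\frac{\epsilon(s,\pi_v)\,q^s}{L(s,\pi_v)\,(1-\alpha q^{-s})}.$$
If $\chi_1$ is ramified, it has conductor $v$, and the last fraction is a Gauss sum times a root of unity. If $\chi_1$ is unramified, the fraction is $q\cdot q^{s-1}-\chi_1(\mathrm{Frob}_v)$. In both cases the right side is a power series in $q^{s-1}$ with algebraic integer coefficients. This proves the claim.

Now write
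$$\prod_{\gamma\in\mathcal K/J}\bigl(Y-(\gamma g')^{p-1}\bigr)=Y^n+\sum_{i=1}^ne_iY^{n-i}.$$
Each $e_i$ is a $p$-integral cusp form of weight $i(p-1)$ and level $\mathfrak n$. Substitute $Y=(g')^{p-1}$, apply $V$, and reduce. Comparing expansions gives
$$h^{(p-1)n}+\sum_{i=1}^nH^i\,V(\bar e_i)\,h^{(p-1)(n-i)}=0.$$
By Lemma 2.1 and (G1), $H^iV(\bar e_i)$ has a pole of order at most $i(p-2)$ along each $Z_\theta$. If $h$ had a pole along some component, the first term would have a strictly larger pole there than every other term. So $h$ is holomorphic.

### 6.2. The prime $2$

Here $k=1$, and both $K/F$ and $\chi$ are unramified above $2$. The lift $\operatorname{Ind}\chi$ has conductor $\mathfrak n$, and its Euler product reduces to (1). However, it need not be odd. We adapt the auxiliary prime trick of Serre and Wiese [W1].

Choose one real place of $K$ above each real place of $F$ that splits. Let $s$ be the product of the sign characters at the chosen places.

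The extension $K(\sqrt{\mathcal O_K^\times})/K$ has $2$-power degree, while $\bar\chi/\bar\chi^c$ is nontrivial of odd order. By Chebotarev's theorem, there is a prime $\mathfrak l\nmid2\mathfrak n$ of $F$, split as $\mathfrak L\mathfrak L^c$ in $K$, such that
$$\bar\chi(\mathfrak L)\ne\bar\chi(\mathfrak L^c)\qquad\text{and}\qquad\left(\frac{u}{\mathfrak L}\right)=s(u)\ \text{ for all }u\in\mathcal O_K^\times.$$
The second condition gives a Hecke character $\xi$ of $K$, of $2$-power order, with sign $s$ and finite conductor $\mathfrak L$.

Both $\operatorname{Ind}(\chi\xi)$ and $\operatorname{Ind}(\chi\xi^c)$ are totally odd. They give newforms of weight one and level $\mathfrak{nl}$. If $f$ denotes the formal expansion (1), their reductions have expansions
$$(1-\bar\chi(\mathfrak L)V_{\mathfrak l})f\qquad\text{and}\qquad(1-\bar\chi(\mathfrak L^c)V_{\mathfrak l})f.$$
Both reductions have character $\det\bar\rho$, which is unramified at $\mathfrak l$. Taking linear combinations shows that $f$ and $V_{\mathfrak l}f$ are mod $2$ forms of weight one and level $U_1(\mathfrak n)\cap U_0(\mathfrak l)$.

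Up to a scalar, $V_{\mathfrak l}$ is translation by a diagonal element of $\mathrm{GL}_2(F_{\mathfrak l})$. The Iwahori invariance of $V_{\mathfrak l}f$ therefore says that $f$ is also fixed by the opposite Iwahori subgroup. These two subgroups generate $\mathrm{GL}_2(\mathcal O_{F_{\mathfrak l}})$, so $f$ has level $\mathfrak n$.

This completes the proof of Theorem B. ∎

## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Pass to a sufficiently small auxiliary level prime to $p$. For large $m$, the cusp form $H^mf$ lifts to characteristic zero; see [DW, §2]. In weight at least two, $T_v$ acts on mod $p$ expansions as $U_v$. The Deligne–Serre lemma therefore gives an ordinary eigenform $g$ of weight $k+m(p-1)$ lifting $\bar\rho_f$.

Local–global compatibility shows that $\mathfrak n(\bar\rho_f)$ divides $\mathfrak n$ away from the auxiliary level. Using two coprime auxiliary levels gives $\mathfrak n(\bar\rho_f)\mid\mathfrak n$.

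Specialise a Hida family through $g$ in weight two, with a character ramified at every $v\mid p$. The resulting form is ordinary and principal series above $p$. So $\bar\rho_f$ is ordinarily modular.

By [Wi, Theorem 2], $\bar\rho_f|_{I_v}$ is an extension of $1$ by $\bar\varepsilon^{\,k-1}$. It splits because the ramification is tame. Since $k+k'-2=p-1$, we obtain
$$(\bar\rho_f\otimes\bar\varepsilon^{\,k'-1})|_{I_v}\cong1\oplus\bar\varepsilon^{\,k'-1}.$$
This twist is ordinarily modular and has the same prime-to-$p$ conductor. Apply Theorem B in weight $k'$. ∎

*Remark.* In [G1], mod $p$ forms are by definition reductions of characteristic zero forms. In the range of that paper our companion lifts as well. Indeed, there $k'\ge2$, and $p\ge5$ is split. If $k'=2$, the inertial characters $\{1,\bar\varepsilon\}$ are not stable under twisting by $\bar\varepsilon^{(p-1)/2}$. So the restriction to $G_{F(\zeta_p)}$ is irreducible, and Theorem B(2) applies.

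*Proof of Corollary C.* The "only if" direction is the theorem of [DW] and [ERX].

Conversely, suppose that $\bar\rho$ is unramified above $p$. It is then reducible at every $v\mid p$. For odd $p$, outside the stated exceptions at $5$, [BLGG, Theorem A] shows that an irreducible modular representation which is reducible at every $v\mid p$ has an ordinary modular lift. So $\bar\rho$ is ordinarily modular in every case. Apply Theorem B with $k=1$. ∎

## References

- [BLGG] T. Barnet-Lamb, T. Gee, D. Geraghty, *Congruences between Hilbert modular forms: constructing ordinary lifts, II*, Math. Res. Lett. 20 (2013).
- [BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).
- [Ca] F. Calegari, *Non-minimal modularity lifting in weight one*, J. reine angew. Math. 740 (2018).
- [CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).
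- [CV] R. Coleman, J. F. Voloch, *Companion forms and Kodaira–Spencer theory*, Invent. Math. 110 (1992).
- [Di] F. Diamond, *Geometric weight-shifting operators on Hilbert modular forms in characteristic p*, J. Inst. Math. Jussieu 22 (2023).
- [DR] P. Deligne, K. Ribet, *Values of abelian L-functions at negative integers over totally real fields*, Invent. Math. 59 (1980).
- [DS] F. Diamond, S. Sasaki, *On Galois representations associated to mod p Hilbert modular forms*, arXiv:2512.02570.
- [DW] M. Dimitrov, G. Wiese, *Unramifiedness of Galois representations attached to Hilbert modular forms mod p of weight 1*, J. Inst. Math. Jussieu 19 (2020).
- [ERX] M. Emerton, D. Reduzzi, L. Xiao, *Unramifiedness of Galois representations arising from Hilbert modular surfaces*, Forum Math. Sigma 5 (2017).
- [G1] T. Gee, *Companion forms over totally real fields*, arXiv:math/0408167.
- [G2] T. Gee, *Companion forms over totally real fields, II*, Duke Math. J. 136 (2007).
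- [G3] T. Gee, *Automorphic lifts of prescribed types*, Math. Ann. 350 (2011).
- [GHT] R. Guralnick, F. Herzig, P. H. Tiep, *Adequate subgroups and indecomposable modules*, J. Eur. Math. Soc. 19 (2017).
- [GK] T. Gee, P. Kassaei, *Companion forms in parallel weight one*, Compos. Math. 149 (2013).
- [GLS] T. Gee, T. Liu, D. Savitt, *The weight part of Serre's conjecture for GL(2)*, Forum Math. Pi 3 (2015).
- [Gr] B. Gross, *A tameness criterion for Galois representations associated to modular forms (mod p)*, Duke Math. J. 61 (1990).
- [HE] M. Hochster, J. Eagon, *Cohen–Macaulay rings, invariant theory, and the generic perfection of determinantal loci*, Amer. J. Math. 93 (1971).
- [Hi] H. Hida, *On p-adic Hecke algebras for GL₂ over totally real fields*, Ann. of Math. 128 (1988); *On nearly ordinary Hecke algebras for GL(2) over totally real fields*, Adv. Stud. Pure Math. 17 (1989).
- [JL] H. Jacquet, R. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114 (1970).
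- [K1] M. Kisin, *Moduli of finite flat group schemes, and modularity*, Ann. of Math. 170 (2009).
- [K2] M. Kisin, *Modularity of 2-adic Barsotti–Tate representations*, Invent. Math. 178 (2009).
- [K3] M. Kisin, *Modularity of 2-dimensional Galois representations*, Current Developments in Mathematics 2005.
- [Ka] P. Kassaei, *Mod p Hilbert modular forms of parallel weight one: the ramified case*, arXiv:1711.01680.
- [KS] H. Kim, F. Shahidi, *Functorial products for GL₂×GL₃ and the symmetric cube for GL₂*, Ann. of Math. 155 (2002).
- [KT] C. Khare, J. Thorne, *Automorphy of some residually S₅ Galois representations*, Math. Z. 286 (2017).
- [KW] C. Khare, J.-P. Wintenberger, *Serre's modularity conjecture (II)*, Invent. Math. 178 (2009).
- [NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).
- [RX] D. Reduzzi, L. Xiao, *Partial Hasse invariants on splitting models of Hilbert modular varieties*, Ann. Sci. Éc. Norm. Supér. 50 (2017).
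- [Sk] C. Skinner, *A note on the p-adic Galois representations attached to Hilbert modular forms*, Doc. Math. 14 (2009).
- [Sn] A. Snowden, *Singularities of ordinary deformation rings*, Math. Z. 288 (2018).
- [Th] J. Thorne, *On the automorphy of l-adic Galois representations with small residual image*, J. Inst. Math. Jussieu 11 (2012).
- [W1] G. Wiese, *Dihedral Galois representations and Katz modular forms*, Doc. Math. 9 (2004).
- [W2] G. Wiese, *On Galois representations of weight one*, Doc. Math. 19 (2014).
- [Wi] A. Wiles, *On ordinary λ-adic representations associated to modular forms*, Invent. Math. 94 (1988).
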